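# A proof of Grünbaum's conjecture on trees and co-trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grünbaum conjectured in 1970 that every 3-connected planar graph has a spanning tree such that both the tree and its co-tree have maximum degree at most 3. The best previous bound was 4. We prove the conjecture.

## 1. Introduction

Let $T$ be a spanning tree of a plane graph $G$. The duals of the edges outside $T$ form a spanning tree of the dual graph $G^*$, the *co-tree* of $T$. Barnette [1] proved that every 3-connected planar graph has a spanning tree of maximum degree at most 3. Grünbaum [6, p. 1148] conjectured that the tree can be chosen so that its co-tree also has maximum degree at most 3. The previously known bounds are as follows.

| Source | Planar graphs | Degree of tree | Degree of co-tree |
|---|---|---|---|
| Biedl [2] | 3-connected | 5 | 5 |
| Ortlieb and Schmidt [10] | 3-connected | 4 | 4 |
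| Ortlieb [8] | 4-connected | 3 | 4 |

Ortlieb [9] also obtained the bounds of [10] together with a bound on the number of vertices of degree 4.

We prove the conjecture for the same class of graphs as in [10]. Let $r_1,r_2,r_3$ be distinct vertices on the outer face of a simple plane graph $G$. Then $G$ is *$\{r_1,r_2,r_3\}$-internally 3-connected* if adding a new vertex adjacent to $r_1,r_2,r_3$ gives a 3-connected graph. A 3-connected plane graph has this property for any three outer vertices.

**Theorem 1.** *Let $G$ be an $\{r_1,r_2,r_3\}$-internally 3-connected plane graph, and let $e_0$ be an outer edge incident with $r_1$. Then $G$ has a spanning tree $T$ such that $T$ and its co-tree both have maximum degree at most 3. Moreover, $r_1,r_2,r_3$ have degree at most 2 in $T$, and $e_0$ is the only outer edge not in $T$.*

*In particular, Grünbaum's conjecture holds.*

Neither bound 3 can be lowered, since there are 3-connected planar graphs without a Hamiltonian path.

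**Method.** Our starting point is that of Ortlieb and Schmidt [10]. The bidirected edges of a Schnyder wood and of its dual form complementary subgraphs of $G$ and $G^*$, each of maximum degree at most 3, and the task is to break their cycles. They work with the minimal Schnyder wood. We instead keep changing the wood by local moves, which are reversals of short directed cycles of the kind studied by Felsner [5].

Every vertex and every face has at most three *tokens*, and each unit of its final degree must be paid for by a token. Section 3 shows how to break the cycles in one part of $G$ or $G^*$ using spare tokens. Section 4 shows that, for a wood with as few components as possible, the primal and dual parts can be modified independently. Section 5 combines the parts.

## 2. States and moves

### Conventions

The graph $G$ is 2-connected. Draw $G$ and $G^*$ together on the sphere, and give dual edges the same name. Throughout, $\Gamma$ is one of $G,G^*$, and $\Gamma^*$ is the other. A *node* is a vertex or a face of $G$. Every edge is incident with four distinct nodes. We write $\varphi$ both for the outer face of $G$ and for the corresponding vertex of $G^*$.

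Two edges of $\Gamma$ *form the angle* $(v,a)$ if they are consecutive around the vertex $v$, with the face $a$ between them. A *dart* $d$ is an edge with a direction, and we use the same letter for its edge. It has a tail, a head, and faces $\operatorname{left}(d)$ and $\operatorname{right}(d)$. We write $d^-$ for the dart preceding $d$ along the face $\operatorname{left}(d)$. All statements below hold for either orientation of the sphere.

Let $Z$ be a connected subgraph of $\Gamma$ that does not have $\varphi$ as a vertex. Let $\Omega(Z)$ be the face of $Z$ containing the point $\varphi$. A *boundary dart* of $Z$ is a dart $d$ of $Z$ with $\operatorname{left}(d)\subseteq\Omega(Z)$. The boundary darts form one closed walk. The successor of $d$ on this walk is found by rotating around the head of $d$, from $d$ through $\operatorname{left}(d)$, to the next edge of $Z$. If an edge lies on a cycle of $Z$, at most one of its two darts is a boundary dart.

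### States

Let $\beta$ assign to each edge $e$ one of its four incident nodes, called the *blank* of $e$. Each of the other three nodes is said to have a *token* on $e$. We call $\beta$ a *state* if $\varphi$ has no token, each $r_i$ has two tokens, and every other node has three tokens.

Apart from elementary facts about plane duality, the following is the only result we quote.

**Theorem 2** (Schnyder woods [3, 4, 7] and their duals [5, Prop. 3]; see also [10, Section 2]). *The edges of $G$ and of $G^*$ can each be directed in one or both directions so that:*

- *of each pair of dual edges, exactly one is bidirected;*
- *$\varphi$ has outdegree 0, each $r_i$ has outdegree 2, and every other vertex of $G$ or $G^*$ has outdegree 3.*

This is a Schnyder wood together with its dual, after forgetting the colours, deleting the half-edges, and contracting the outer triangle of the suspended dual to $\varphi$. Take as the blank of each edge the head of the unidirected member of its dual pair. This gives a state, so states exist.

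In a given state, an edge is *solid in $\Gamma$* if its blank is a face of $\Gamma$. Both its ends then have a token on it. If its blank is a vertex $v$ of $\Gamma$, it is an *arc into $v$*. Every edge is solid in exactly one of $G$ and $G^*$. A *solid cycle* is a cycle of solid edges. We often use that an edge at $v$ carrying no token of $v$ is an arc into $v$.

### Moves

There are two kinds of *moves in $\Gamma$*.

* **Slide at $v$ from $e$ to $e'$.** The edges $e,e'$ form an angle $(v,a)$, the blank of $e$ is $a$, and the blank of $e'$ is $v$. Exchange these two blanks. Thus $e$ becomes an arc into $v$, and the *target* $e'$ becomes solid.
* **Turn at $v$.** The vertex $v$ has degree 3 in $\Gamma$, and the blanks of its three edges are the three distinct faces at $v$. Replace the blank of each of these edges by the other face of that edge.

Moves preserve the number of tokens of every node, so they take states to states.

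**Lemma 3.** *Let $Z$ be a connected subgraph of $\Gamma$ that does not have $\varphi$ as a vertex. Suppose that in a state $\beta$ every vertex of $Z$ has at least two tokens on $Z$. Then at least three boundary darts $d$ of $Z$ satisfy $\beta(d)=\operatorname{left}(d)$.*

*Proof.* Let $K$ be the connected subgraph formed by all vertices and edges of $\Gamma$ outside the open set $\Omega(Z)$. Suppose it has $n$ vertices, $m$ edges, and $k$ faces other than $\Omega(Z)$, so that $n-m+k=1$. Let $Z$ have $b$ boundary darts, of which $x$ satisfy $\beta(d)=\operatorname{left}(d)$.

Count the $3m$ tokens on $K$. Each of the exceptional nodes $\varphi,r_1,r_2,r_3$ lies in $\Omega(Z)$ or is a vertex on its boundary. So the $k$ faces contribute three tokens each, as do the vertices of $K$ not on that boundary. There are at most $b$ vertices on the boundary, and they contribute at least two tokens each. The faces of $\Gamma$ inside $\Omega(Z)$ contribute $b-x$ tokens. Hence
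$$3m\ge 3k+(3n-b)+(b-x),$$
which gives $x\ge3$. ∎

## 3. Breaking the cycles in one graph

In this section, "vertex", "face", "solid" and "move" refer to $\Gamma$.

### 3.1 Positions

A *frame* is a quadruple $\Pi=(Z,\beta,P,N)$, where:

- $Z$ is a subgraph of $\Gamma$ that does not have $\varphi$ as a vertex;
- $\beta$ is a state in which the solid edges of $Z$ form a connected spanning subgraph of $Z$;
- $N\subseteq P$ are sets of darts of $Z$, and the edges of $N$ are solid.

We will walk along the boundary of $Z$, looking for an edge to remove. The set $P$ records darts already passed, and $N$ records those whose face token has been spent.

In any state, a *cycle edge* is an edge on a solid cycle of $Z$. A move is *eligible* if:

- all solid edges that it changes are cycle edges;
- it changes no edge of $N$;
- it is not a slide from a dart $d\in P$ at the tail of $d$.

An eligible slide with target outside $Z$ is an *escape*. Every other eligible move is *legal*. A state is *reachable* if it arises from $\beta$ by a sequence of legal moves.

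A legal move changes no edge outside $Z$, so it preserves the number of tokens that each node has on $Z$. It keeps the solid edges of $Z$ connected and spanning. Every changed edge that is solid after the move is a cycle edge after the move.

An edge is *live* if it is a cycle edge in some reachable state. A dart $d$ is *exposed* in a state if it is a cycle edge with blank $\operatorname{left}(d)$. It is *exposable* if it is exposed in some reachable state. Darts outside $Z$ are not exposable.

A *gap* of $Z$ at a vertex $v$ of $Z$ is a maximal run of consecutive edges around $v$ that are not in $Z$. It is *token-free* if none of its edges carries a token of $v$.

A frame is a *position* if it satisfies the following conditions.

**(P1)** No reachable state admits an escape at a vertex $v$ whose target lies in a token-free gap at $v$.

**(P2)** Every $d\in P$ is a boundary dart with $\beta(d)\in\{\operatorname{head}(d),\operatorname{right}(d)\}$, and neither $d$ nor $d^-$ is exposable.

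**(P3)** The head of every $d\in N$ has at most two tokens on $Z$. In every reachable state, every solid cycle of $Z$ through $d$, traversed in the direction of $d$, continues after $d$ with a dart of $P$.

The condition on the blank in (P2) holds in all reachable states. Indeed, the blank of $d$ could become its tail only by an ineligible slide, and a move making it $\operatorname{left}(d)$ would expose $d$. In particular, the tail of $d$ always has a token on $d$.

A vertex is *sealed* if no reachable state admits an escape at it. By (P1), **every vertex with three tokens on $Z$ is sealed.**

A *restriction* of $\Pi$ is a frame $\Pi'=(Z',\beta',P',N')$ such that $Z'\subseteq Z$, the state $\beta'$ is reachable in $\Pi$, and $P'$ and $N'$ contain all darts of $P$ and $N$, respectively, that lie in $Z'$.

**Lemma 4.** *Let $\Pi'$ be a restriction of a position $\Pi$. Every move eligible in $\Pi'$ is eligible in $\Pi$, and every state reachable in $\Pi'$ is reachable in $\Pi$. In $\Pi'$, condition (P2) holds for the darts inherited from $P$, and (P3) holds for those inherited from $N$. Condition (P1) holds provided that no edge of $Z$ outside $Z'$ is, in $\beta'$, an arc lying in a token-free gap of $Z'$ at its head.*

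*Proof.* The assertions before the last follow from the definitions and from $\Omega(Z)\subseteq\Omega(Z')$. Under the proviso, an escape violating (P1) in $\Pi'$ has its target outside $Z$. The gap of $Z$ containing this target is contained in a token-free gap of $Z'$. This contradicts (P1) for $\Pi$. ∎

A position is *prime* if $Z$ has at least one edge and all its edges are live. Every vertex of a prime position has at least two tokens on $Z$.

A *core* of a position is a component $Y$ of the graph formed by its live edges. We regard it as a frame with the state $\beta$ and with those darts of $P$ and $N$ that lie in $Y$.

**Lemma 5.** *Every core of a position is a prime position, and every escape from a core is an escape from $Z$. Sequences of legal moves in different cores can be concatenated to a sequence of legal moves in $Z$. Edges outside the cores never change, and the solid edges of $Z$ outside the cores form a tree when the cores are contracted.*

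*Proof.* The edges changed by a legal move are live and share a vertex, so they belong to one core. The solid cycles of $Z$ through them belong to the same core. Thus the legality of the move depends only on the blanks in that core. Moves in different cores can therefore be separated and concatenated freely. In particular, every edge of a core $Y$ can be made a cycle edge by moves within $Y$.

Consider the graph on $V(Y)$ formed by the solid edges of $Y$. A legal slide within $Y$ removes an edge of a cycle of this graph and adds an edge that closes a cycle. So the vertex sets of its components never change. Each edge of $Y$ is solid at some time, and $Y$ is connected. Hence this graph is connected, and $Y$ is a frame.

An eligible slide from an edge of $Y$ to an edge of $Z$ makes its target live, so the target belongs to $Y$. Hence escapes from $Y$ are escapes from $Z$, and (P1) is inherited. Conditions (P2) and (P3) are inherited by Lemma 4.

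Finally, a solid edge of $Z$ that is not live is a bridge of the connected graph of solid edges of $Z$. ∎

### 3.2 Solutions

A *solution* of a position consists of:

1. a reachable state $\gamma$;
2. a spanning tree $T$ of $Z$ whose edges are solid in $\gamma$ and which contains the edges of $N$; the other solid edges of $Z$ are called *cut edges*;
3. for each cut edge $f$, a *lender*: an edge of $T$, not an edge of $N$, that forms an angle with $f$ on the face $\gamma(f)$ and carries a token of that face.

Distinct cut edges must have distinct lenders. A *solution with $f$ unpaid* is defined in the same way, except that one cut edge $f$ has no lender.

The reason for this definition is that cutting $f$ raises the co-tree degree of both its faces. One of them has a token on $f$. The other uses its token on the lender, where it is not needed.

An *entrance* of a prime position with $P=\emptyset$ is a triple $(r,g,c)$ such that:

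- $r$ is a sealed vertex with exactly two tokens on $Z$;
- $g$ is an edge at $r$ that is not in $Z$ and lies in $\Omega(Z)$, and $c$ is a face at $g$;
- when we rotate around $r$ from $g$ through $c$, all edges strictly between $g$ and the first edge of $Z$ are arcs into $r$.

**Proposition 6.** *Let $\Pi=(Z,\beta,P,N)$ be a prime position.*

**(a)** *If $P\ne\emptyset$, then $\Pi$ has a solution.*

**(b)** *Let $P=\emptyset$, and let $f$ be an exposable boundary dart whose tail has exactly two tokens on $Z$. Then $\Pi$ has a solution with $f$ unpaid in which the blank of $f$ is $\operatorname{left}(f)$.*

**(c)** *Let $P=\emptyset$, and let $(r,g,c)$ be an entrance. Then $\Pi$ has either a solution, or a solution with an unpaid edge that has blank $c$ and forms the angle $(r,c)$ with $g$.*

*Proof.* The *size* of a position is the number of darts of $Z$ not in $P$. We prove all three statements by induction on the size. By Lemma 5, the induction hypothesis applies to all cores of any position smaller than $\Pi$. We begin with three claims.

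**Claim 1.** *Let $\Pi'=(Z',\beta',P',N')$ be a position smaller than $\Pi$, and let $d$ be a dart with tail $u$. Suppose that either $d\in P'$, or $d\in P$ and $\Pi'$ is a restriction of $\Pi$ with $Z'=Z-d$. Then the core of $\Pi'$ containing $u$, if there is one, has a solution.*

Let $Y$ be this core. If it contains a dart of $P'$, use (a). Otherwise $d$ is not in $Y$, so $u$ has one token on $d$ and two on $Y$.

In the first case, $u$ has three tokens on $Z'$ and is sealed in $\Pi'$. In the second case, $u$ has three tokens on $Z$ and is sealed in $\Pi$. Since $d$ is not an arc into $u$, it is then sealed in $\Pi'$ as well. By Lemma 5, $u$ is sealed in $Y$.

Thus $(u,d,\operatorname{left}(d))$ is an entrance of $Y$, and (c) applies. An unpaid edge would be $d^-$ with blank $\operatorname{left}(d^-)$. A cut edge lies on a solid cycle, so $d^-$ would be exposable, contrary to (P2). This proves Claim 1.

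**Claim 2.** *Let $\Pi'=(Z',\beta',P',N')$ be a position smaller than $\Pi$, and let $\rho$ be a vertex on the boundary of $\Omega(Z')$. Suppose that the core containing $\rho$, if there is one, has a solution. Then $\Pi'$ has a solution. Moreover, if a vertex $s\ne\rho$ has just one token on $Z'$, the edge carrying it is not a lender in this solution.*

Root the tree of Lemma 5 at $\rho$, or at the core containing $\rho$. Let $Y$ be a core not containing $\rho$, let $g$ be its parent edge, and let $r$ be the end of $g$ in $Y$. If $Y$ contains a dart of $P'$, solve it by (a). Assume that it does not.

The vertex $r$ has one token on $g$ and two on $Y$, so it is sealed. If $g$ is the edge of a dart in $N'$, then $r$ is the tail of that dart by (P3), and Claim 1 solves $Y$.

Otherwise, let $c$ be the face that has a token on $g$. The vertex $\rho$ lies in $\Omega(Y)$, and some path from $\rho$ meets $Y$ only in $r$ and ends with $g$. So $g$ lies in $\Omega(Y)$, and $(r,g,c)$ is an entrance. Apply (c), and make $g$ the lender of the unpaid edge if there is one.

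Now concatenate the moves made in the cores. Take the union of their trees and the solid edges of $Z'$ outside the cores. Different cores have different parent edges, so this is a solution. If $s\neq\rho$ has just one token on $Z'$, the edge carrying it is neither in a core nor the parent edge of a core. This proves Claim 2.

**Claim 3.** *If $f\notin P$ is a boundary dart of $Z$ and neither $f$ nor $f^-$ is exposable, then $\Pi$ has a solution.*

As $\Pi$ is prime, $f$ is a cycle edge in some reachable state $\beta'$. Necessarily $\beta'(f)=\operatorname{right}(f)$. By Lemma 4, $(Z,\beta',P\cup\{f\},N)$ is a smaller position. Claims 1 and 2, with $\rho$ the tail of $f$, give a solution of it. This is also a solution of $\Pi$, which proves Claim 3.

**Proof of (b).** Choose a reachable state $\beta'$ in which $f$ is exposed. By Lemma 4, $(Z-f,\beta',\emptyset,\emptyset)$ is a smaller position. The tail $\rho$ of $f$ has only one token on $Z-f$, so it is in no core. Apply Claim 2, and add $f$ as an unpaid cut edge.

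**Proof of (c).** Rotate around $r$ from $g$ through $c$, and let $f$ be the first edge of $Z$ met, directed away from $r$. Since $P=\emptyset$, we may orient the sphere so that the rotation arrives at $f$ through $\operatorname{left}(f)$. Then $f$ is a boundary dart, and $f^-$ is not in $Z$.

If $f$ is not exposable, use Claim 3. Suppose $f$ is exposable. Then $f^-$ is not an arc into $r$, since otherwise the slide from the exposed $f$ to $f^-$ would be an escape at $r$. So the edge of $f^-$ is $g$, and $\operatorname{left}(f)=c$. Now apply (b).

**Proof of (a).** By Lemma 3 and (P2), not every boundary dart belongs to $P$. So some $e\in P$ is followed on the boundary walk by a dart $f\notin P$. Let $u$ be the tail of $e$, and let $s$ be the head of $e$, which is the tail of $f$. Every edge of $Z$ lies on a cycle, so the reverses of $e$ and $f$ are not boundary darts and are not in $P$.

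The dart $f^-$ is either $e$ or outside $Z$, so it is not exposable. By Claim 3, we may assume that $f$ is exposed in some reachable state $\beta_1$.

We have $e\notin N$. Otherwise $e$ and $f$ would carry the only tokens of $s$ on $Z$. The solid cycle through $f$ would then contain $e$, and (P3) would give $f\in P$.

Order the edges of $\Gamma$ at $s$ by rotating from $e$ through $\operatorname{left}(e)$. The edges strictly between $e$ and $f$ in this order are outside $Z$.

***Case 1: an edge strictly between $e$ and $f$ carries a token of $s$.***

Then $s$ has exactly two tokens on $Z$. Let $q$ be the edge that forms the angle $(s,\operatorname{right}(e))$ with $e$.

Suppose first that $e$ is solid in $\beta_1$ and $q=f$. The blank of $e$ is then $\operatorname{right}(e)=\operatorname{right}(f)$, and this face has a token on $f$. The solid cycle through $f$ contains $e$. So $(Z-e,\beta_1,P\setminus\{e\},N)$ is a smaller position by Lemma 4. Solve it by Claims 1 and 2 with $\rho=u$.

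In this position, $f$ carries the only token of $s$. Hence $f$ stays unchanged, belongs to the tree, and is not a lender. Add $e$ as a cut edge with lender $f$. This solves $\Pi$.

In the remaining situations, we find a reachable state $\beta_2$ in which $e$ is an arc into $s$. If $e$ is not solid in $\beta_1$, take $\beta_2=\beta_1$. If $e$ is solid and $q\ne f$, then $e$ is a cycle edge as before, and $q$ is an arc into $s$. The slide at $s$ from $e$ to $q$ is eligible. Every gap at $s$ other than the one between $e$ and $f$ is token-free, so the slide is legal by (P1). Let $\beta_2$ be its result.

In $Z-e$, the arc $e$ lies in a gap at $s$ that is not token-free. By Lemma 4, $(Z-e,\beta_2,P\setminus\{e\},N)$ is a smaller position. Claims 1 and 2 with $\rho=u$ give a solution of it. Since $e$ is not solid, this also solves $\Pi$.

***Case 2: no edge strictly between $e$ and $f$ carries a token of $s$.***

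There is then no edge strictly between $e$ and $f$, since otherwise the slide from $f$ to $f^-$ in $\beta_1$ would violate (P1). So $e$ and $f$ form the angle $(s,c)$, where
$$c=\operatorname{left}(e)=\operatorname{left}(f)=\beta_1(f).$$
If $e$ were an arc into $s$, the slide from $f$ to $e$ would expose $e$, contrary to (P2). Hence $e$ is solid in $\beta_1$ and carries a token of $c$.

We will cut $f$ with lender $e$. Consider the restriction
$$\Pi_1=(Z-f,\ \beta_1,\ P,\ N\cup\{e\}).$$
By Lemma 4, it satisfies all conditions for a position except possibly (P3) for $e$. Note that $s$ has at most two tokens on $Z-f$. If $e$ is not live in $\Pi_1$, then (P3) holds for $e$, and we put $\Pi'=\Pi_1$.

Suppose instead that $e$ is live in $\Pi_1$. Let $h$ be the first edge after $f$, in our order at $s$, that is live in $\Pi_1$. Direct $h$ away from $s$. A cycle through $e$ uses a second edge at $s$, so $h\ne e$.

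*We claim that $h$ is not exposable in $\Pi_1$.* Suppose it is exposed in a state $\gamma$ reachable in $\Pi_1$. In $\gamma$, the three tokens of $s$ are on $e,f,h$. Thus $s$ is sealed in $\Pi$, and all other edges at $s$ are arcs into $s$. The solid cycle of $Z-f$ through $h$ contains $e$. The dart $h$ is not in $P$, by (P2), and its reverse is not in $N$, by (P3). So none of $e,f,h$ is an edge of $N$.

If there were an edge strictly between $f$ and $h$, the slide at $s$ from $h$ to $h^-$ would be eligible in $\Pi_1$. As $s$ is sealed in $\Pi$, it would be legal. This would make $h^-$ live in $\Pi_1$, contrary to the choice of $h$. So $e,f,h$ are consecutive around $s$. There are now two possibilities.

- **$s$ has degree 3 in $\Gamma$.** The blanks $\operatorname{right}(e)$, $\operatorname{left}(f)$ and $\operatorname{left}(h)$ are the three faces at $s$. All three edges are cycle edges of $Z$. So the turn at $s$ is legal in $\Pi$, and it exposes $e$.
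- **$s$ has larger degree.** The edge $q$ forming the angle $(s,\operatorname{right}(e))$ with $e$ is an arc into $s$. As $s$ is sealed, the slide at $s$ from $e$ to $q$ is legal in $\Pi$. After it, the solid edges of $Z-f$ are still connected and spanning, because $e$ lay on a solid cycle of $Z-f$. So $f$ is still a cycle edge. The slide at $s$ from $f$ to $e$ is now legal in $\Pi$, and it exposes $e$.

Both possibilities contradict (P2) for $\Pi$. So $h$ is not exposable in $\Pi_1$.

Choose a state $\beta_2$, reachable in $\Pi_1$, in which $h$ is a cycle edge. Then $\beta_2(h)=\operatorname{right}(h)$, and all edges strictly between $f$ and $h$ are arcs into $s$. Obtain $Z'$ from $Z-f$ by deleting those of them that it contains. Let $P'$ consist of $h$ and the darts of $P$ in $Z'$, and put
$$\Pi'=(Z',\ \beta_2,\ P',\ N\cup\{e\}).$$
This is a restriction of both $\Pi$ and $\Pi_1$. By Lemma 4, the following checks show that it is a position.

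- (P1): The deleted arcs lie in the gap at $s$ containing $f$, which is not token-free.
- (P2) for $h$: The dart $h$ follows $e$ on the boundary walk of $Z'$. It is not exposable, its blank is $\operatorname{right}(h)$, and $h^-$ is outside $Z'$.
- (P3) for $e$: In all reachable states, the only tokens of $s$ on $Z'$ are on $e$ and on $h\in P'$.

Whether or not $e$ is live in $\Pi_1$, we have now defined a position $\Pi'$ smaller than $\Pi$. If $s$ belongs to a core of $\Pi'$, that core contains the dart $e\in P$ and has a solution by (a). So Claim 2 with $\rho=s$ solves $\Pi'$.

Since $e$ was added to $N$, in this solution it is unchanged, belongs to the tree, and is not a lender. Add $f$ as a cut edge with lender $e$. This solves $\Pi$ and completes the induction. ∎

## 4. Separating the primal from the dual

Call a state *optimal* if the spanning subgraph $H$ of $G$ formed by its solid edges has as few components as possible.

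The number $|E(H)|$ is the same in all states, since the number of blanks at each face is fixed. If $H$ has $\kappa$ components, then by Euler's formula the solid spanning subgraph of $G^*$ has $1+|E(H)|-|V(G)|+\kappa$ components. So optimality means the same for $G$ and for $G^*$.

A move in $\Gamma$ is *admissible* if every solid edge it changes lies on a solid cycle of $\Gamma$.

**Lemma 7.** *Apply an admissible move in $\Gamma$ to an optimal state. Then:*

1. *the new state is optimal;*
2. *every changed edge that is solid in $\Gamma$ afterwards lies on a solid cycle of $\Gamma$;*
3. *the solid cycles of $\Gamma^*$ are unchanged. In particular, the target of an admissible slide does not lie on a solid cycle of $\Gamma^*$.*

*Proof.* A turn does not change the set of solid edges. Consider a slide from $e$ to $e'$. Removing $e$ does not change the components of the solid subgraph of $\Gamma$. By optimality, adding $e'$ does not merge two components. This gives (1) and (2).

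An edge whose ends are joined by a solid path of $\Gamma$ cannot lie on a solid cycle of $\Gamma^*$, since the path would have to cross that cycle. This applies to $e'$ before the slide and to $e$ after it, which gives (3). ∎

Fix an optimal state $\beta_0$. A *primal sequence* is a sequence of admissible moves in $G$ starting from $\beta_0$. A *dual sequence* is such a sequence in $G^*$. We call solid cycles of $G$ *primal cycles*, and those of $G^*$ *dual cycles*.

**Lemma 8.** *Let a primal sequence pass through the states $\beta_0,\dots,\beta_m$, and a dual sequence through $\beta^0=\beta_0,\beta^1,\dots,\beta^n$.*

1. *No edge is changed by both sequences. Making the changes of the first $i$ primal and the first $j$ dual moves gives an optimal state $\beta_i^j$. It has the primal cycles of $\beta_i$ and the dual cycles of $\beta^j$.*
2. *Every slide in $G$ that is admissible in $\beta_m^n$ is admissible in $\beta_m$. The same holds for $G^*$ and $\beta^n$.*

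*Proof.* (1) We prove the assertion for the initial segments of lengths $i$ and $j$, by induction on $i+j$. If $i=0$ or $j=0$, it follows from Lemma 7. Let $i,j\ge1$.

Let $B$ be the set of edges lying on a dual cycle in one of $\beta^0,\dots,\beta^j$. By Lemma 7(2), $B$ contains all edges changed by the first $j$ dual moves. For $i'<i$, no edge of $B$ lies on a primal cycle of $\beta_{i'}$. Otherwise, by induction, it would be solid in both $G$ and $G^*$ in some $\beta_{i'}^{j'}$. So the first $i-1$ primal moves change no edge of $B$, and the $i$-th can do so only if it is a slide with target $e'\in B$.

Suppose this happens. Then $e'$ has the same blank in $\beta_0$ as in $\beta_{i-1}$, so it is solid in $G^*$ in $\beta_0$. Let $k\le j$ be least such that $e'$ lies on a dual cycle of $\beta^k$. An admissible dual move changes a solid edge of $G^*$ only when that edge lies on a dual cycle. So the first $k$ dual moves do not change $e'$. The slide is therefore admissible in the optimal state $\beta_{i-1}^k$, where its target lies on a dual cycle. This contradicts Lemma 7(3).

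Hence the $i$-th primal move changes no edge of $B$. It is admissible in $\beta_{i-1}^j$ and produces $\beta_i^j$. By Lemma 7, this state is optimal and has the dual cycles of $\beta^j$. By symmetry, it has the primal cycles of $\beta_i$.

(2) Let the slide go from $e$ to $e'$. By (1), $e$ lies on a primal cycle of $\beta_m$ and is not changed by the dual sequence. It remains to show that the dual sequence does not change $e'$.

Suppose it does, for the last time in move $k$. After that move $e'$ is solid in $G^*$, so it lies on a dual cycle by Lemma 7(2). The slide is admissible in $\beta_m^k$, again contradicting Lemma 7(3). ∎

Call the states $\beta_m^n$ arising in this way *compound*. Let $L$ be the set of edges that lie on a primal cycle after some primal sequence, and define $L^*$ dually. The *pieces of $G$* are the components of the subgraph of $G$ formed by $L$. The *pieces of $G^*$* are the components of the subgraph of $G^*$ formed by $L^*$. Since $\varphi$ has no token, it is not a vertex of any piece.

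**Lemma 9.**

1. *The pieces of $G$ and of $G^*$ are pairwise disjoint subsets of the sphere.*
2. *In a compound state, every primal or dual cycle lies in a piece.*
3. *Let $X$ be a piece, and let $\beta$ be a compound state obtained without changing any edge of $X$. Then $(X,\beta,\emptyset,\emptyset)$ is a prime position, all its vertices are sealed, and all its reachable states are compound.*

*Proof.* By Lemma 8(1), an edge of $L\cap L^*$ would be solid in both $G$ and $G^*$ in some compound state. So $L\cap L^*=\emptyset$, which gives (1). Statement (2) also follows from Lemma 8(1).

For (3), assume by symmetry that $X$ is a piece of $G$. By Lemma 7(2), each move of a primal sequence changes edges of only one piece, and its admissibility depends only on the blanks in that piece. Exactly as in the proof of Lemma 5, every edge of $X$ can be put on a solid cycle by moves within $X$, and the solid edges of $X$ form a connected spanning subgraph of $X$.

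Legal moves in $X$ can be appended to the primal sequence defining $\beta$, so all reachable states are compound. By Lemma 8(2), an escape from a reachable state could be appended as well. Its target would then belong to $L$ and share a vertex with $X$, so it would belong to $X$. This is a contradiction, so there are no escapes. ∎

## 5. Proof of Theorem 1

Starting from $\beta_0$, we treat the pieces one at a time. To *treat* a piece $X$, we apply Proposition 6 to the position of Lemma 9(3), pass to the state of the solution, and record its cut edges and lenders. This changes no blank outside $X$, and the current state $\beta$ remains compound. The order of treatment is specified below.

At each stage, assign every edge that has not been cut to the graph, $G$ or $G^*$, in which it is solid. Assign every cut edge to the other graph. Let $T_\Gamma$ be the spanning subgraph of $\Gamma$ formed by the edges assigned to $\Gamma$. Thus $T_G$ and $T_{G^*}$ are always complementary. They have three further properties.

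**(A)** *For each piece $X$ of $\Gamma$, the graph $T_\Gamma\cap X$ is a connected spanning subgraph of $X$. It is a tree if $X$ has been treated.*

This follows from Lemma 9(3) and the definition of a solution.

**(B)** *Let an edge $x$ of $T_\Gamma$ belong to a piece $Y$ of $\Gamma^*$. Then $x$ lies on no cycle of $T_\Gamma$, and on no path of $T_\Gamma$ with both ends in $\Omega(Y)$.*

Indeed, by (A), $Y$ contains a cycle through $x$ whose other edges are all in $T_{\Gamma^*}$. The graph $T_\Gamma$ crosses this cycle only at $x$, and $\Omega(Y)$ lies on one side of it.

**(C)** *Every cycle of $T_\Gamma$ lies in an untreated piece of $\Gamma$.*

By (B), such a cycle contains no cut edge, so it is solid in $\Gamma$. Now use Lemma 9(2) and (A).

We will maintain the following property as well.

**(D)** *Every cut edge other than $e_0$ has a lender, and no lender belongs to an untreated piece.*

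In particular, the blank and the assignment of a lender never change again.

### The first piece

Since $\varphi$ has no token, every outer edge has blank $\varphi$. So the outer cycle is solid and lies in a piece $X_0$ of $G$. The vertex $r_1$ has exactly two tokens, both on $X_0$. Direct $e_0$ away from $r_1$, and orient the sphere so that $\varphi$ is on its left. Treat $X_0$ by Proposition 6(b), with $e_0$ unpaid.

### The other pieces

The pieces are connected and pairwise disjoint, and they avoid the point $\varphi$. So we can choose an outermost untreated piece $X$, meaning that $X\subseteq\Omega(Y)$ for every other untreated piece $Y$. Let $X$ be a piece of $\Gamma$. Put $o=r_1$ if $\Gamma=G$, and $o=\varphi$ if $\Gamma=G^*$. Then $o\in\Omega(Y)$ for every untreated piece $Y$, including $X$.

There is a path in $T_\Gamma$ from $o$ to $X$. Otherwise, by (A) and cut–cycle duality, a cycle of $T_{\Gamma^*}$ would separate $o$ from $X$. By (C) it would lie in an untreated piece $Y$ of $\Gamma^*$, although both $o$ and $X$ lie in $\Omega(Y)$.

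Take a shortest such path $W$. Let $r\in X$ be its last vertex and $g$ its last edge. Then $g$ lies in $\Omega(X)$. It belongs to no piece of $\Gamma$, because it meets $X$ and is not in $X$. By (B), $W$ uses no edge of an untreated piece of $\Gamma^*$.

We now choose a face $c$ of $\Gamma$ that has a token on $g$. Recall that $r$ is sealed and has at least two tokens on $X$.

- Suppose $r$ has a token on $g$. Let $c$ be any face with a token on $g$.
- Suppose $\beta(g)=r$. Then $g$ is solid in $\Gamma^*$ but assigned to $\Gamma$, so it is a cut edge. It is not $e_0$, whose blank is $\varphi$. By (D), it has a lender $g'$ outside $X$. This edge is next to $g$ around $r$ and carries a token of $r$. Both faces at $g$ have a token on $g$. Let $c$ be the one that is not in the angle between $g$ and $g'$ at $r$.

In both cases $r$ has exactly two tokens on $X$, and its third token is on $g$ or $g'$. Rotating from $g$ through $c$, we therefore meet only arcs into $r$ before reaching $X$. So $(r,g,c)$ is an entrance.

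Treat $X$ by Proposition 6(c). If there is an unpaid edge, make $g$ its lender. This preserves (D). Call $g$ the *entrance edge* of $X$.

### The final trees

When all pieces have been treated, $T_G$ and $T_{G^*}$ are acyclic by (C). They are complementary, so by cut–cycle duality $T_G$ is a spanning tree and $T_{G^*}$ is its co-tree.

We check that different pieces of $\Gamma$ have different entrance edges. When $X$ is treated, the end of $g$ other than $r$ is joined to $o$ in $T_\Gamma-g$ by a path that uses no edge of an untreated piece of $\Gamma^*$. Such a path continues to exist. Treating a piece of $\Gamma^*$ does not affect it. When a piece of $\Gamma$ is treated, the path can be rerouted within that piece by (A). Hence $r$ is the end of $g$ farther from $o$ in the final tree, and so $g$ determines $X$.

All other lenders lie in the piece for which they were chosen, whereas entrance edges of pieces of $\Gamma$ lie in no piece of $\Gamma$. Consequently, all lenders used for the pieces of $\Gamma$ are distinct, and they all belong to $T_\Gamma$.

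Finally, let $v$ be a vertex of $\Gamma$. We charge each edge $x$ of $T_\Gamma$ at $v$ to a token of $v$.

- If $v$ has a token on $x$, charge $x$ to that token.
- Otherwise $\beta(x)=v$, so $x$ is a cut edge of a piece of $\Gamma^*$. Unless $x=e_0$ and $v=\varphi$, it has a lender. The lender belongs to $T_{\Gamma^*}$ and carries a token of $v$. Charge $x$ to that token.

No token is charged twice, because charges of the first kind use tokens on distinct edges of $T_\Gamma$, and charges of the second kind use tokens on distinct edges of $T_{\Gamma^*}$.

So every node other than $\varphi$ has degree at most its number of tokens. This number is 3 in general and 2 for $r_1,r_2,r_3$. The only edge of $T_{G^*}$ at $\varphi$ is $e_0$. Thus $T=T_G$ satisfies Theorem 1. ∎
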